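\documentclass{amsart}
\usepackage{amsmath, amssymb, amsthm}

\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{prop}{Proposition}[section]
\newtheorem{coro}[prop]{Corollary}
\newtheorem{lemm}[prop]{Lemma}
\newtheorem{theo}[prop]{Theorem}

\theoremstyle{definition}
\newtheorem{defi}[prop]{Definition}
\newtheorem{exam}[prop]{Example}

\begin{document}

\title{Finite complete rewriting systems for small cancellation groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A question of Otto asks whether every automatic group has a finite complete rewriting system. Small cancellation groups are automatic, but such systems have been constructed only for special families of them, such as surface groups. We prove that every group with a finite $C(6)$, $C(4)$-$T(4)$ or $C(3)$-$T(6)$ presentation has a finite complete rewriting system.
\end{abstract}

\maketitle

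\section{Introduction}
Let $\langle X\mid R\rangle$ be a finite group presentation whose relators are non-empty and cyclically reduced. Denote by $R^*$ the set of cyclic permutations of the relators and of their inverses. A \emph{piece} is a non-empty common prefix of two distinct words of $R^*$. The presentation satisfies $C(p)$ if no word of $R^*$ is a concatenation of fewer than $p$ pieces. It satisfies $T(q)$ if, whenever $3\le h<q$ and $r_1,\ldots,r_h\in R^*$ are such that $r_{i+1}\ne r_i^{-1}$ for all $i$ modulo $h$, one of the words $r_ir_{i+1}$ is freely reduced. The three classical \emph{small cancellation conditions} are $C(6)$, $C(4)$-$T(4)$ and $C(3)$-$T(6)$; see \cite[Chapter~V]{LyS}.

For instance, every $C'(1/6)$ presentation satisfies $C(6)$, and the standard presentation of an Artin group whose defining graph has no triangle satisfies $C(4)$-$T(4)$. None of the three conditions forces the group to be hyperbolic, since each of them is compatible with the presence of $\mathbb Z^2$ as a subgroup. However, Gersten and Short \cite{GeS} proved that all three force it to be automatic.

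An automatic structure provides normal forms for the elements of a group. One may hope to reach these more simply, by applying finitely many substitutions to a word, anywhere and in any order.

\begin{defi}\label{D:FCRS}
Let $A$ be a finite set that generates a group $G$ as a monoid, and denote by $\overline w$ the element represented by a word $w$ over $A$. A \emph{finite complete rewriting system} for $G$ is a finite set of \emph{rules} $u\to v$, with $\overline u=\overline v$, such that:
\begin{enumerate}
\item no word admits an infinite sequence of transformations, each replacing a factor $u$ by $v$ for some rule $u\to v$;
\item each element of $G$ is represented by exactly one \emph{irreducible} word, that is, one word to which no rule applies.
\end{enumerate}
\end{defi}

Otto asked in 1998 whether every automatic group has such a system; see \cite{OSM} and Problem~91 of the RTA list of open problems. Among small cancellation groups, positive answers have been obtained for surface groups \cite{LeC,Her}, triangle-free Artin groups \cite{HeM} and alternating knot groups \cite{Cho}. Recently Gray and Linton \cite{GrL} dealt with finitely generated virtually free-by-cyclic groups, and deduced the case of small cancellation groups with one relator. That route is not available when the Euler characteristic is positive, as it is for torsion-free small cancellation groups with many relators. To our knowledge, no published result covers even all $C'(1/6)$ groups.

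Our main result answers the question for the whole class considered by Gersten and Short.

\begin{theo}\label{TH1}
Every group with a finite $C(6)$, $C(4)$-$T(4)$ or $C(3)$-$T(6)$ presentation has a finite complete rewriting system.
\end{theo}

Relators are allowed to be proper powers, and there is no bound on the lengths of pieces.

The main case is that of $C(6)$. Here the group acts on a systolic complex, by a construction of Wise \cite{Wis,OsP}, and systolic complexes carry canonical paths that are recognised locally \cite{JaS}. But those paths are sequences of simplices lying in many orbits, so they belong to a groupoid rather than to the group. This is a genuine difficulty: it is not known whether finite complete rewriting systems pass to free factors, or to subgroups of finite index \cite{PrW,GrL}. We avoid it by using a particular feature of Wise's complex, which is the hypothesis of the next theorem.

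\begin{theo}\label{TH2}
Let a group $G$ act with finite vertex stabilisers on a locally finite systolic complex $W$. Suppose that $W$ has a simplex $\sigma$ such that every edge of $W$ is contained in a translate of $\sigma$. Then $G$ has a finite complete rewriting system.
\end{theo}

This also applies, for example, to the fundamental group of a triangle of finite groups all of whose angles are at most $\pi/3$ \cite{Sta}. Without any hypothesis on the orbits, we obtain a system after adding a free factor; in the language of \cite{GrL}, the group \emph{stably} has one.

\begin{theo}\label{TH3}
Let a group $G$ act with finite vertex stabilisers and $k+1$ orbits of vertices on a locally finite weakly modular graph. Then $G*F_k$ has a finite complete rewriting system. In particular, every systolic group and every Helly group stably has a finite complete rewriting system.
\end{theo}

All three theorems are derived from a metric condition on Cayley graphs, which we call Property~$P$. It asks that the failure of a vertex to lie on a geodesic be detectable near that vertex, and that geodesics from nearby vertices to a common target can be made to merge within a bounded distance. Our normal form repeatedly moves to a vertex where they merge. It is thus a greedy normal form, in the tradition of Garside normal forms, normal cube paths \cite{NiR} and directed geodesics \cite{JaS}. The main argument shows that anything wrong with the first letter of a word is already visible in a prefix of bounded length.

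Our alphabets are in general larger than $X\cup X^{-1}$, and Otto's question for arbitrary automatic groups is not settled here.

Section~\ref{sec:P} introduces Property~$P$, shows that it yields a finite complete rewriting system, and verifies it for weakly modular graphs. In Section~\ref{sec:sc} we establish it for the groups of Theorem~\ref{TH2}, whose natural Cayley graphs need not be weakly modular, and then turn to small cancellation presentations. The theorems are proved in Section~\ref{sec:final}.

\section{Property $P$ and rewriting systems}\label{sec:P}

\subsection{Preliminaries}
Graphs are simple and connected unless we say otherwise, and are identified with their vertex sets, equipped with the path metric $d$. The closed ball of radius $r$ about $x$ is denoted by $B(x,r)$. For vertices $x,y,z$, we define the \emph{excess}
$$e_{x,y}(z)=d(x,z)+d(z,y)-d(x,y)\ge 0$$
and the \emph{interval} $I(x,y)=\{z\mid e_{x,y}(z)=0\}$. The triangle inequality gives
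\begin{equation}\label{eq:mono}
t\in I(z,y)\ \Longrightarrow\ e_{x,y}(t)\le e_{x,y}(z).
\end{equation}
In particular, if $z\in I(x,y)$ then $I(z,y)\subseteq I(x,y)$, and symmetrically $I(x,z)\subseteq I(x,y)$.

Cayley graphs are taken with respect to finite symmetric generating sets that do not contain $1$. The group acts on the left, and we write $|g|=d(1,g)$.

\subsection{Gates}

\begin{defi}\label{D:gate}
Let $r\ge1$. A vertex $z$ is an \emph{$r$-gate} for the pair $(x,y)$ if $z\in I(u,y)$ for every $u\in B(x,r)$.
\end{defi}

The vertex $y$ is always an $r$-gate for $(x,y)$, and every $r$-gate lies in $I(x,y)$. If $x\ne y$ then $x$ is not an $r$-gate, because it has a neighbour closer to $y$.

\begin{defi}\label{D:P}
Let $\rho,\kappa$ be positive integers. A graph satisfies \emph{Property~$P(\rho,\kappa)$} if, for all vertices $x$ and $y$:
\begin{enumerate}
\item[(P1)] for every $z\notin I(x,y)$ there is $z'\in B(z,\rho)$ with $e_{x,y}(z')<e_{x,y}(z)$;
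\item[(P2)] the ball $B(x,\kappa)$ contains a $\rho$-gate for $(x,y)$.
\end{enumerate}
It satisfies \emph{Property~$P$} if this holds for some $\rho$ and $\kappa$.
\end{defi}

The two conditions interact as follows: passing through many small gates amounts to passing through a large one.

\begin{lemm}\label{L:iterate}
Assume that a graph satisfies Property~$P(\rho,\kappa)$, and let $r\ge1$. Suppose that $x_0,\ldots,x_{2r},y$ are vertices such that $x_{i+1}$ is a $\rho$-gate for $(x_i,y)$ whenever $0\le i<2r$. Then $x_{2r}$ is an $r$-gate for $(x_0,y)$. Consequently every pair $(x,y)$ has an $r$-gate in $B(x,2r\kappa)$.
\end{lemm}

\begin{proof}
Let $u\in B(x_0,r)$, and write $e=e_{u,y}$. Then $e(x_0)\le 2d(u,x_0)\le 2r$. For every $z\in B(x_i,\rho)$ we have $x_{i+1}\in I(z,y)$, and hence $e(x_{i+1})\le e(z)$ by \eqref{eq:mono}. If $e(x_i)=0$, we take $z=x_i$ and get $e(x_{i+1})=0$. Otherwise (P1) provides $z$ with $e(z)<e(x_i)$, and we get $e(x_{i+1})<e(x_i)$. So $e(x_{2r})=0$, as required. The last assertion follows by applying (P2) repeatedly.
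\end{proof}

\subsection{Normal words}
We now prove the following criterion.

\begin{prop}\label{P:criterion}
If a Cayley graph of $G$ satisfies Property~$P$, then $G$ has a finite complete rewriting system.
\end{prop}

Throughout this subsection we fix a Cayley graph of $G$ satisfying Property $P(\rho,\kappa)$. Our alphabet is $A=B(1,\kappa)\setminus\{1\}$. For $g\in G$, set
$$\nu(g)=\sum_{u\in B(1,\rho)}\big(d(u,g)-|g|\big).$$
Choose a total order $<$ on $A$ such that $\nu(a)<\nu(b)$ implies $a<b$. For $g\neq1$ the set $A\cap I(1,g)$ is non-empty; we call its least element the \emph{head} of $g$, and denote it by $h(g)$.

\begin{lemm}\label{L:head}
For $g\ne1$, the head $h(g)$ is a $\rho$-gate for $(1,g)$.
\end{lemm}

\begin{proof}
Let $a\in A\cap I(1,g)$. Since $d(a,g)=|g|-|a|$, we have
$$\nu(a)-\nu(g)=\sum_{u\in B(1,\rho)}\big(d(u,a)+d(a,g)-d(u,g)\big)=\sum_{u\in B(1,\rho)}e_{u,g}(a).$$
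So $\nu(a)\ge\nu(g)$, with equality precisely when $a$ is a $\rho$-gate for $(1,g)$. By (P2), such a gate exists in $B(1,\kappa)$. It lies in $I(1,g)$ and differs from $1$, so it belongs to $A\cap I(1,g)$. Hence the minimum of $\nu$ on that set is $\nu(g)$, and by the choice of the order it is attained at $h(g)$.
\end{proof}

Define the \emph{weight} of a word $a_1\cdots a_n$ over $A$ to be $|a_1|+\cdots+|a_n|$. Write $u\prec v$ if $u$ has smaller weight than $v$, or if the weights are equal and $u$ precedes $v$ lexicographically. There are finitely many words of each weight, so $\prec$ is a well-order. A word cannot be a proper prefix of a word of the same weight, so $u\prec v$ implies $w_1uw_2\prec w_1vw_2$ for all words $w_1,w_2$.

We denote by $N(g)$ the least word representing $g$, and call the words $N(g)$ \emph{normal}. Every factor of a normal word is normal, and $N(1)$ is the empty word. The weight of $N(g)$ is $|g|$. For $g\ne1$, the first letters of the words of weight $|g|$ that represent $g$ are exactly the elements of $A\cap I(1,g)$. Therefore
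\begin{equation}\label{eq:normal}
N(g)=h(g)\,N\big(h(g)^{-1}g\big).
\end{equation}

\begin{lemm}\label{L:local}
A word over $A$ is normal provided that all its factors with at most $4\kappa+1$ letters are normal.
\end{lemm}

\begin{proof}
Let $w=a_1\cdots a_n$ be such a word, and let $g=\overline w$. We use induction on $n$. So we may suppose that $n>4\kappa+1$ and that $a_2\cdots a_n$ is normal. By \eqref{eq:normal}, it is enough to prove that $g\ne1$ and $a_1=h(g)$.

Set $x_i=\overline{a_1\cdots a_{i+1}}$ for $0\le i\le4\kappa$, and $z=x_{4\kappa}$. For $i<4\kappa$, the non-empty word $a_{i+2}\cdots a_n$ is normal, so $a_{i+2}=h(x_i^{-1}g)$. By Lemma~\ref{L:head} and left translation, $x_{i+1}$ is a $\rho$-gate for $(x_i,g)$. Lemma~\ref{L:iterate} now shows that $z$ is a $2\kappa$-gate for $(a_1,g)$. Since $B(1,\kappa)\subseteq B(a_1,2\kappa)$, we obtain
\begin{equation}\label{eq:biggate}
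z\in I(u,g)\quad\text{for all }u\in B(1,\kappa).
\end{equation}

The word $a_1\cdots a_{4\kappa+1}$ is normal by hypothesis, so $z\ne1$ and $a_1=h(z)$. By \eqref{eq:biggate} with $u=1$, we have $z\in I(1,g)$. It follows that $g\ne1$ and that $a_1\in I(1,z)\subseteq I(1,g)$. Hence $b=h(g)$ satisfies $b\le a_1$. Using \eqref{eq:biggate} with $u=b$, we find
$$|z|+d(z,g)=|g|=|b|+d(b,g)=|b|+d(b,z)+d(z,g).$$
So $b\in I(1,z)$, and therefore $a_1=h(z)\le b$. Thus $a_1=b$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{P:criterion}]
Take the rules $u\to N(\overline u)$, where $u$ ranges over the non-normal words with at most $4\kappa+1$ letters. These are finite in number. Each application of a rule decreases a word with respect to $\prec$, so every sequence of transformations is finite. By Lemma~\ref{L:local}, the irreducible words are exactly the normal words, and each element of $G$ is represented by just one of these.
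\end{proof}

\subsection{The case of weakly modular graphs}

\begin{defi}\label{D:WM}
A graph is \emph{weakly modular} if the following holds for all vertices $u,v,w$ with $v\ne w$ and $d(u,v)=d(u,w)=n\ge1$. If $v$ and $w$ are adjacent, or have a common neighbour at distance $n+1$ from $u$, then they have a common neighbour at distance $n-1$ from $u$.
\end{defi}

We refer to $u$ as the \emph{base}. A general reference for these graphs is \cite{CCHO}. We need two families of examples.

A graph is \emph{Helly} if every family of pairwise intersecting balls has a common vertex. Such a graph is weakly modular, as one sees by considering the balls $B(v,1)$, $B(w,1)$ and $B(u,n-1)$.

A graph is \emph{bridged} if it has no isometrically embedded cycle of length greater than $3$. A simplicial complex is \emph{systolic} if it is connected and simply connected, and the link of each vertex is a flag complex with no induced cycle of length $4$ or $5$. The $1$-skeleton of a systolic complex is bridged, and bridged graphs are weakly modular \cite{Che}.

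A group is called \emph{Helly} (respectively \emph{systolic}) if it acts properly and cocompactly on a locally finite Helly graph (respectively systolic complex).

\begin{prop}\label{P:WM}
A weakly modular graph whose vertices have degree at most $D$, where $D\ge1$, satisfies Property~$P(1,D)$.
\end{prop}

We treat the two conditions in turn. The first is closely related to known facts about metric triangles in weakly modular graphs (see \cite{CCHO}), but we give a direct proof.

\begin{lemm}\label{L:WM1}
Let $x,y,z$ be vertices of a weakly modular graph. Suppose that
\begin{equation}\tag{$*$}
d(v,y)=d(z,y)+1\quad\text{for every neighbour $v$ of $z$ in $I(z,x)$.}
\end{equation}
Then $z\in I(x,y)$.
\end{lemm}

\begin{proof}
We argue by induction on $m=d(z,x)$, the case $m=0$ being trivial. Let $m\ge1$ and $n=d(z,y)$.

First we observe that no neighbour $s$ of $z$ satisfies both $d(s,y)=n-1$ and $d(s,x)\le m$. If $d(s,x)<m$, this is part of $(*)$. If $d(s,x)=m$, then weak modularity with base $x$ gives a common neighbour of $s$ and $z$ in $I(z,x)$. Its distance from $y$ is at most $n$, contrary to $(*)$.

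Now choose a neighbour $v$ of $z$ in $I(z,x)$, so that $d(v,y)=n+1$. We claim that $(*)$ holds with $v$ in place of $z$. If not, $v$ has a neighbour $t$ with $d(t,x)=m-2$ and $d(t,y)\in\{n,n+1\}$. If $d(t,y)=n$, put $t'=t$. Otherwise, let $t'$ be a common neighbour of $v$ and $t$ with $d(t',y)=n$. In both cases $t'$ is a neighbour of $v$ with $d(t',y)=n$ and $d(t',x)\le m-1$. In particular $t'\ne z$, and so $n\geq1$. Since $v$ is a common neighbour of $z$ and $t'$, weak modularity with base $y$ gives a common neighbour $s$ of $z$ and $t'$ with $d(s,y)=n-1$. But then $d(s,x)\le m$, contradicting our observation.

By induction, $v\in I(x,y)$. Hence $d(x,y)=(m-1)+(n+1)=m+n$.
\end{proof}

\begin{lemm}\label{L:WM2}
In a weakly modular graph, let $u$ be a neighbour of $x$ in $I(x,y)$, and let $z\in I(x,y)\setminus I(u,y)$. Then $z$ has a neighbour in $I(z,y)\cap I(u,y)$.
\end{lemm}

\begin{proof}
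We argue by induction on $d(x,z)$. If $z=x$, then $u$ is such a neighbour. Otherwise, let $p$ be a neighbour of $z$ in $I(x,z)$. Then $p\in I(x,y)$ and $z\in I(p,y)$, so $p\notin I(u,y)$. By induction, $p$ has a neighbour $p'$ in $I(p,y)\cap I(u,y)$. The vertices $z$ and $p'$ are distinct, and both are neighbours of $p$ that are closer than $p$ to $y$. So they have a common neighbour that is closer still. It lies in $I(z,y)$, and in $I(p',y)\subseteq I(u,y)$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{P:WM}]
If $z\notin I(x,y)$, then by Lemma~\ref{L:WM1} some neighbour of $z$ is closer to $x$ and no farther from $y$. This proves (P1).

For (P2), we may suppose that $x\ne y$. Let $U$ be the set of neighbours of $x$ in $I(x,y)$. Start with $z=x$. As long as there is $u\in U$ with $z\notin I(u,y)$, replace $z$ by the neighbour given by Lemma~\ref{L:WM2}. By \eqref{eq:mono}, the new vertex still lies in every interval $I(u',y)$ that contained the old one. So, after at most $|U|\le D$ steps, we reach a vertex $z\in I(x,y)$ that lies in $I(u,y)$ for all $u\in U$.

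It remains to consider a neighbour $u$ of $x$ outside $U$. If $d(u,y)=d(x,y)+1$, then $x\in I(u,y)$. If $d(u,y)=d(x,y)$, then $u$ and $x$ have a common neighbour in $U$, and this lies in $I(u,y)$. In both cases $z\in I(u,y)$. So $z$ is a $1$-gate for $(x,y)$.
\end{proof}

\begin{coro}\label{C:WM}
A group with a weakly modular Cayley graph has a finite complete rewriting system.
\end{coro}

\section{Small cancellation groups}\label{sec:sc}

\subsection{Systolic complexes with a covering simplex}
In this subsection $G$, $W$ and $\sigma$ are as in Theorem~\ref{TH2}. We identify $W$ with its $1$-skeleton, whose metric we denote by $d_W$, and $\sigma$ with its set of vertices. Every vertex of $W$ lies in a translate of $\sigma$. The set
$$S=\{g\in G\setminus\{1\}\mid g\sigma\cap\sigma\ne\emptyset\}$$
is finite and symmetric.

\begin{lemm}\label{L:dist}
The set $S$ generates $G$. For $g\ne g'$, the associated word metric is given by $d(g,g')=1+d_W(g\sigma,g'\sigma)$.
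\end{lemm}

\begin{proof}
Take a shortest path from $g\sigma$ to $g'\sigma$, of length $n$ say, and choose translates $g_1\sigma,\ldots,g_n\sigma$ containing its successive edges. Consecutive terms of the sequence $g,g_1,\ldots,g_n,g'$ are equal or differ by an element of $S$. So $S$ generates $G$, and $d(g,g')\le n+1$.

Conversely, let $g=g_0,g_1,\ldots,g_m=g'$ be a path in the Cayley graph, and choose $w_i\in g_{i-1}\sigma\cap g_i\sigma$ for $1\le i\le m$. Then $w_i$ and $w_{i+1}$ lie in the simplex $g_i\sigma$, so $n\le m-1$.
\end{proof}

Denote by $\Gamma$ the Cayley graph of $G$ with respect to $S$. Corollary~\ref{C:WM} does not apply to it in general.

\begin{exam}
Let $W$ be the tiling of the plane by equilateral triangles, and let $G$ be generated by the reflections in the sides of a triangle $\sigma$. Then $\Gamma$ has the triangles as vertices, two of them being adjacent when they meet. Identify the vertices of $W$ with $\mathbb Z^2$, so that the neighbours of the origin are $\pm(1,0)$, $\pm(0,1)$ and $\pm(1,-1)$. Consider the triangles
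\begin{gather*}
u=\{(3,-4),(3,-5),(4,-5)\},\\
v=\{(0,0),(1,0),(1,-1)\},\qquad w=\{(2,0),(3,0),(3,-1)\}.
\end{gather*}
Then $d(u,v)=d(u,w)=4$. The common neighbours of $v$ and $w$ are the two triangles that contain $(1,0)$ and $(2,0)$, and their distances from $u$ are $5$ and $4$. So $\Gamma$ is not weakly modular.
\end{exam}

Nevertheless, we have the following.

\begin{prop}\label{P:systolic}
The graph $\Gamma$ satisfies Property~$P$.
\end{prop}

To prove this we compare $\Gamma$ with a third graph $W^+$. It is obtained from $W$ by adding a new vertex $g$ for each $g\in G$, and joining it to every vertex of $g\sigma$. We write $d^+$, $e^+$ and $I^+$ for distances, excesses and intervals in $W^+$, and keep $d$, $e$ and $I$ for those in $\Gamma$.

The neighbours of a new vertex are pairwise adjacent. So a new vertex is never an interior vertex of a geodesic, and lies on no isometrically embedded cycle of length greater than $3$. Hence $W$ is isometrically embedded in $W^+$, and $W^+$ is bridged. Moreover $W^+$ is locally finite and has finitely many orbits of vertices, so its degrees are bounded by some $D$. By Proposition~\ref{P:WM}, it satisfies Property~$P(1,D)$.

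For $g,g'\in G$ and $w\in W$, we have $d^+(g,w)=1+d_W(g\sigma,w)$. So Lemma~\ref{L:dist} gives
\begin{align}
d^+(g,g')&=d(g,g')+1&&\text{if }g\ne g',\label{eq:plus}\\
d(g,g')&\le d^+(g,w)&&\text{if }w\in g'\sigma.\label{eq:near}
\end{align}
The next lemma allows us to replace a vertex of $W$ by a group element without any loss of length.

\begin{lemm}\label{L:replace}
Let $w\in W$ and $y\in G$. There exists $z\in G$ such that, for all $x\in G\setminus\{y\}$,
$$d(x,z)\le d^+(x,w)\quad\text{and}\quad e_{x,y}(z)\le e^+_{x,y}(w).$$
\end{lemm}

\begin{proof}
We first find $z$ with $w\in z\sigma$ and $d(z,y)\le d^+(w,y)-1$. If $w\in y\sigma$, take $z=y$. Otherwise, let $w'\in W$ be the second vertex of a geodesic of $W^+$ from $w$ to $y$, and choose $z$ such that $z\sigma$ contains the edge $\{w,w'\}$. By \eqref{eq:near}, we have $d(y,z)\le d^+(y,w')=d^+(w,y)-1$.

The first inequality of the lemma is now \eqref{eq:near}. Together with \eqref{eq:plus}, it yields
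$$e_{x,y}(z)\le d^+(x,w)+\big(d^+(w,y)-1\big)-\big(d^+(x,y)-1\big)=e^+_{x,y}(w).\qedhere$$
\end{proof}

\begin{proof}[Proof of Proposition~\ref{P:systolic}]
We verify Property~$P(2,6D)$. Let $x,y\in G$. Both conditions are clear when $x=y$, so suppose that $x\ne y$.

For (P1), let $z\in G\setminus I(x,y)$. Then $z\ne x,y$, so \eqref{eq:plus} gives $e^+_{x,y}(z)=e_{x,y}(z)+1\ge2$. Applying (P1) in $W^+$ once or twice, we find a vertex $w$ of $W^+$ with
$$d^+(z,w)\le2\quad\text{and}\quad e^+_{x,y}(w)\le e^+_{x,y}(z)-2<e_{x,y}(z).$$
If $w\in G$, put $z'=w$; then $d(z,z')\le 1$ and $e_{x,y}(z')\le e^+_{x,y}(w)$, by \eqref{eq:plus}. If $w\in W$, let $z'$ be the element given by Lemma~\ref{L:replace} for $w$ and $y$; then $d(z,z')\le d^+(z,w)\le2$, and again $e_{x,y}(z')\le e^+_{x,y}(w)$. In both cases $z'$ is as required.

For (P2), Lemma~\ref{L:iterate} provides a $3$-gate $w$ for $(x,y)$ in $W^+$, with $d^+(x,w)\le6D$. If $w=y$, then $d(x,y)\le6D$, and $y$ is a $2$-gate for $(x,y)$ in $\Gamma$. Otherwise $w$ is an interior vertex of a geodesic from $x$ to $y$, so $w\in W$. Let $z$ be the element given by Lemma~\ref{L:replace} for $w$ and $y$, so that $d(x,z)\le6D$. If $u\in G$ and $d(x,u)\le2$, then $d^+(x,u)\le3$, and so $w\in I^+(u,y)$. This forces $u\ne y$, and hence $e_{u,y}(z)\le e^+_{u,y}(w)=0$. Thus $z$ is a $2$-gate for $(x,y)$ in $\Gamma$.
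\end{proof}

\subsection{Small cancellation complexes}
We begin by removing degenerate presentations.

\begin{lemm}\label{L:reduce}
Let $G=\langle X\mid R\rangle$ satisfy one of the three small cancellation conditions, and suppose that $a\in X$ is not a piece. Then $G$ is the free product of a cyclic group and a group that has a presentation on $X\setminus\{a\}$ satisfying the same condition.
\end{lemm}

\begin{proof}
If $a$ occurs in no word of $R^*$, it generates a free factor. Otherwise exactly one word $r\in R^*$ begins with $a$, and every word of $R^*$ that involves $a^{\pm1}$ is a cyclic permutation of $r^{\pm1}$. The letter $a^{-1}$ does not occur in $r$, because a non-trivial element of a free group is not conjugate to its inverse. Every cyclic permutation of $r$ that begins with $a$ is equal to $r$. So $r=(au)^n$ for some $n\ge1$ and some word $u$ that does not involve $a$.

Replacing the generator $a$ by $au$ shows that $G$ is the free product of $\mathbb Z/n\mathbb Z$ and the group presented by the remaining generators and relators. Finally, deleting relators preserves $C(p)$ and $T(q)$.
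\end{proof}

For the rest of this subsection, we assume that $X$ is non-empty and that every generator is a piece. The inverse of each generator is then a piece too, so under $C(p)$ every relator has length at least $p$.

Let $K$ be the universal cover of the presentation complex, in which $2$-cells with the same boundary cycle have been identified. It is locally finite and simply connected, its vertex set is $G$, and each of its edges lies in a closed $2$-cell. We call the closed $2$-cells simply \emph{cells}.

The \emph{Wise complex} $W(K)$ is the nerve of the cover of $K$ by its cells. The \emph{thickening} $T(K)$ is the simplicial complex whose simplices are the sets of vertices of $K$ that lie in a common cell. Its $1$-skeleton is a Cayley graph of $G$. We use the following two known results.

\begin{prop}[\cite{Wis}, {\cite[Theorem~7.10]{OsP}}]\label{P:Wise}
If the presentation satisfies $C(6)$, then $W(K)$ is systolic.
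\end{prop}

\begin{prop}[{\cite[Section~6]{CCGHO}}; see also {\cite[Section~3]{HuO}}]\label{P:Helly}
If the presentation satisfies $C(4)$-$T(4)$, then the $1$-skeleton of $T(K)$ is a Helly graph.
\end{prop}

The corresponding statement for $C(3)$-$T(6)$ rests on an observation of Pride \cite{Pri} about links. We include the argument.

\begin{lemm}\label{L:T6}
If the presentation satisfies $C(3)$-$T(6)$, then $T(K)$ is systolic.
\end{lemm}

\begin{proof}
Let $\Lambda$ be the link of a vertex $v$ of $K$, a graph that need not be connected. Condition $T(6)$ says that $\Lambda$ has no cyclically reduced closed path of length $3$, $4$ or $5$. There are no loops, since relators are cyclically reduced. There are no cycles of length $2$, since going twice around one would give a path of length $4$. So $\Lambda$ has girth at least $6$.

Make each cell a regular Euclidean polygon with unit sides. All angles lie in $[\pi/3,\pi)$, so $K$ is CAT$(0)$ by the link condition \cite[Chapter~II.5]{BrH}. A path in $\Lambda$ that joins the ends of an edge without crossing it has angular length at least $5\pi/3$. Hence each polygon maps to $K$ by a local isometry, and therefore embeds as a convex subset \cite[Proposition~II.4.14]{BrH}. It follows that the intersection of two distinct cells is empty, a vertex or an edge.

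Consequently, the link of $v$ in $T(K)$ is obtained from $\Lambda$ by enlarging each edge to a simplex, in such a way that each added vertex belongs to only one of these simplices. Since $\Lambda$ has no triangle, this link is a flag complex. An induced cycle of length at least $4$ in it contains no added vertex, so lies in $\Lambda$ and has length at least $6$.

Finally, every edge of $T(K)$ is homotopic to an edge path of $K$, and the boundary of every cell lies in a simplex of $T(K)$. As $K$ is simply connected, so is $T(K)$.
\end{proof}

\subsection{Proofs of Theorems~\ref{TH2}, \ref{TH1} and~\ref{TH3}}\label{sec:final}

\begin{proof}[Proof of Theorem~\ref{TH2}]
Combine Propositions~\ref{P:systolic} and~\ref{P:criterion}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{TH1}]
Cyclic groups have finite complete rewriting systems. By the normal form theorem for free products, the union of two such systems over disjoint alphabets is a finite complete rewriting system for the free product of the two groups. So, by Lemma~\ref{L:reduce} and induction on $|X|$, we may assume that $X$ is non-empty and that every generator is a piece.

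Suppose that the presentation satisfies $C(6)$. The complex $W(K)$ is locally finite, and is systolic by Proposition~\ref{P:Wise}. The stabiliser in $G$ of a cell acts freely on the finitely many vertices of that cell, so is finite. Let $\sigma$ be the simplex of $W(K)$ formed by the cells that contain the vertex $1$. Two cells that intersect have a common vertex $g\in G$, and then both belong to $g\sigma$. So every edge of $W(K)$ lies in a translate of $\sigma$, and Theorem~\ref{TH2} applies.

In the other two cases, the $1$-skeleton of $T(K)$ is a weakly modular Cayley graph of $G$, by Proposition~\ref{P:Helly} and Lemma~\ref{L:T6}. So Corollary~\ref{C:WM} applies.
\end{proof}

Propositions~\ref{P:Wise} and~\ref{P:Helly} are proved in \cite{OsP} and \cite{CCGHO} for graphical small cancellation complexes. The last two paragraphs therefore apply also to finite graphical $C(6)$ and $C(4)$-$T(4)$ presentations, once the generators that label no edge of the defining graph have been split off as a free factor.

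\begin{proof}[Proof of Theorem~\ref{TH3}]
Let $v_0,\ldots,v_k$ represent the orbits of vertices. We first make the action free. Let $Y$ be the graph with vertex set $G\times\{0,\ldots,k\}$, in which distinct vertices $(g,i)$ and $(g',j)$ are adjacent when $gv_i$ and $g'v_j$ are equal or adjacent. It is locally finite. The projection $(g,i)\mapsto gv_i$ preserves the distance between any two vertices with distinct images.

The graph $Y$ is weakly modular. Indeed, let $u,v,w,n$ be as in Definition~\ref{D:WM}. If $n=1$, then $u$ is the required common neighbour. If $n\ge2$, then the images of $v$ and $w$, whether equal or not, have a common neighbour at distance $n-1$ from the image of $u$, and any lift of it will do.

Now let $t_1,\ldots,t_k$ be a basis of $F_k$, put $t_0=1$, and let $\widehat G=G*F_k$. Consider the graph $\widehat Y$ with vertex set $\widehat G$ defined by right multiplication by the finite symmetric set
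$$\{t_i^{-1}gt_j\mid (1,i)\text{ and }(g,j)\text{ are adjacent in }Y\}.$$
It is the union of copies of $Y$, one for each coset $fG$, given by $(g,j)\mapsto fgt_j$. An element $x$ lies in the copies indexed by the cosets $xt_i^{-1}G$. So the incidence graph between elements and copies is the Bass--Serre tree of the following splitting of $\widehat G$: there are two vertices, with groups $G$ and $\{1\}$, joined by $k+1$ edges with trivial groups. Thus $\widehat Y$ is connected, so is a Cayley graph of $\widehat G$, and it consists of copies of $Y$ glued at vertices in the pattern of a tree.

Let $u,v,w$ be vertices of $\widehat Y$ as in Definition~\ref{D:WM}. If $v$ and $w$ are adjacent, they lie in a common copy of $Y$. If they have a common neighbour farther from $u$, then all three lie in a common copy, because all geodesics from that neighbour to $u$ start in the same copy. Let $u'$ be the vertex of this copy that is closest to $u$. Every path from $u$ to the copy passes through $u'$. Weak modularity of $Y$ with base $u'$ therefore gives the required common neighbour of $v$ and $w$. So $\widehat Y$ is weakly modular, and the result follows from Corollary~\ref{C:WM}.
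\end{proof}

\end{document}
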